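# Power lower bounds for real compositions of quadratic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r*s$ be the least $n$ such that the product of a sum of $r$ squares and a sum of $s$ squares is a sum of $n$ squares of real bilinear forms. We prove that $r*s\ge\frac12 s^{1+c_L}$ whenever $s\le r^L$, where $c_L>0$ depends only on $L$. Hence $r*s=O(s)$ forces $r=s^{o(1)}$. This is a robust form of the Hurwitz–Radon theorem, and it bounds the centre of any two-step nilpotent Lie algebra that satisfies the $H$-type identity on a subspace of proportional dimension. We also prove the explicit bound $r*s\ge rs/(4+\sqrt3\,(rs)^{3/8})$.

## 1. Introduction

A *composition of size* $[r,s,n]$ is an identity
$$(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=z_1^2+\dots+z_n^2$$
in which each $z_k$ is a real bilinear form in $x$ and $y$. Hurwitz's problem, which dates from 1898, is to determine the least possible $n$, written $r*s$. The standard reference is [Sh].

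The case $n=s$ is the algebra underlying the Lie groups of $H$-type [Ka, GKM], and it is understood through Clifford modules. The Hurwitz–Radon theorem gives $r\le 2\log_2 s+2$. The coefficients can be taken in $\{0,\pm1\}$, which is why $H$-type groups have lattices [CD]. Furutani and Markina [FM] extended this integrality to indefinite signature.

For $n>s$ there is no Clifford module, and no integrality theorem is available. We show that a strong form of the Hurwitz–Radon restriction nevertheless survives when $n$ is any constant multiple of $s$.

### Previous results

* The classical topological bounds use only that the map $(x,y)\mapsto z$ has no zero divisors. They cannot exceed $r+s-1$, because polynomial multiplication has none. Refinements by Lam and Yiu that use the norm improve individual values [Sh, Ch. 15]. On the diagonal, topology gives $m*m\ge(2-o(1))m$; see [HWY2].
* For integer coefficients, Hrubeš, Wigderson and Yehudayoff [HWY2] proved $n=\Omega(m^{6/5})$ when $r=s=m$.
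* The Hurwitz–Radon construction gives $m*m=O(m^2/\log m)$. With complex coefficients, Hrubeš [Hr] obtained $O(m^{1.62})$. Zhang and Zhu [ZZ] showed that the real and complex problems differ.
* The preprint [NC] reports that Liu and Sra have recently established the sum-of-squares lower bound sought in [HWY1]. I understand this to be a bound $m^{1+\varepsilon}$ for $r=s=m$, valid even over $\mathbb C$. I have not seen their manuscripts and do not know their exponent.

### Results

**Theorem A.** *Let $L\ge1$ be an integer and $c_L=(80L)^{-8L}$. If $s\le r^L$, then*
$$r*s\ \ge\ \tfrac12\, s^{1+c_L}.$$

Theorem A does not follow from diagonal bounds by the usual reduction. The inequality $s*s\le\lceil s/r\rceil\,(r*s)$ turns a diagonal bound $m^{1+\varepsilon}$ into $r*s\gtrsim rs^{\varepsilon}$ for $r\le s$. A bound valid over $\mathbb C$ has $\varepsilon\le0.62$ by [Hr], so this gives nothing when $r\le s^{0.38}$. To my knowledge, even $(r*s)/s\to\infty$ was unknown for $r=s^\alpha$ with $\alpha>0$ small.

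**Corollary.** *Fix $C\ge1$.*

1. *A composition of size $[r,s,n]$ with $n\le Cs$ has $r\le s^{O(\log\log\log s/\log\log s)}$ as $s\to\infty$.*
2. *Let $\mathfrak v\oplus\mathfrak z$ be a two-step nilpotent Lie algebra with an inner product, centre $\mathfrak z$ and $\mathfrak v=\mathfrak z^\perp$. Define $j(z)$ by $\langle j(z)u,v\rangle=\langle z,[u,v]\rangle$. Suppose that $|j(z)w|=|z||w|$ for all $z\in\mathfrak z$ and all $w$ in a subspace of $\mathfrak v$ of dimension at least $(\dim\mathfrak v)/C$. Then $\dim\mathfrak z\le(\dim\mathfrak v)^{o(1)}$.*
3. *Real orthogonal designs [TJC] of rate at least $1/C$ have decoding delay superpolynomial in the number of antennas.*

If the identity in part 2 is weakened to $j(z)w\ne0$ for nonzero $z,w$, polynomial multiplication gives examples with $\dim\mathfrak z\ge(\dim\mathfrak v)/3$.

Near the diagonal we obtain a much better exponent than $c_L$.

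**Theorem B.** *For all $r,s\ge1$,*
$$r*s\ \ge\ \frac{rs}{4+\sqrt3\,(rs)^{3/8}}.$$
*In particular, $m*m\ge(3^{-1/2}-o(1))\,m^{5/4}$.*

For example, $256*256\ge571$. Theorem B raises the exponent of [HWY2] and removes its integrality hypothesis. I do not claim priority for superlinear growth on the diagonal, or that $5/4$ exceeds the exponent of Liu and Sra.

Both theorems hold over every formally real field, by passing to a real closure and applying Tarski's principle. I do not know whether $n=O(s)$ forces $r=O(\log s)$, or whether $m*m=m^{2-o(1)}$.

### Method

The Gram operator of a composition is $I+J$, where $J$ changes sign under partial transposition. Odd tensor powers of $J$ therefore have zero expectation on real product vectors. This limits how much a tensor power of the composition can stretch such a vector (Lemma 1).

If $n/s$ is small, the operators $A_a^\top A_b$ defined below commute to a small extent on average. We use this to compress two copies of $\mathbb R^s$ into one (Lemma 2). Iterating the compression produces a product vector that is stretched too much.

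The description by $I+J$ is due to Parker and Toth; see [CW, §2]. Partial transposition and tensor powers are standard tools of quantum information theory [Pe]. The last step of Lemma 2 is the level-set argument from Cheeger's inequality. The only non-elementary result used is interpolation for Schatten norms.

## 2. The Gram operator

Let $V=\mathbb R^r$ and $W=\mathbb R^s$. A composition is a linear map $T:V\otimes W\to\mathbb R^n$ with $|T(x\otimes y)|=|x||y|$. Put $A_ay=T(e_a\otimes y)$. Polarization gives
$$A_a^\top A_a=I,\qquad A_a^\top A_b=-A_b^\top A_a\quad(a\ne b).\tag{1}$$
Hence, with $E_{ab}$ the matrix units,
$$G:=T^\top T=I+J,\qquad J=\sum_{a<b}(E_{ab}-E_{ba})\otimes A_a^\top A_b.\tag{2}$$
So $J$ is a sum of tensor products of two skew-symmetric matrices.

Put $\rho=\min(r,s)$. A vector of $V\otimes W$ has a singular value decomposition $v=\sum_{i\le\rho}\sigma_i\,x_i\otimes y_i$. Then $|Tv|\le\sum\sigma_i\le\sqrt\rho\,|v|$, so
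$$0\le G\le\rho I.\tag{3}$$

**Lemma 1.** *Let $M_k$ be the maximum of $|T^{\otimes k}(x\otimes y)|^2$ over unit vectors $x\in V^{\otimes k}$ and $y\in W^{\otimes k}$. Then $M_k\le2^{k^2}r^{\lfloor k/2\rfloor}$.*

*Proof.* For $S\subseteq\{1,\dots,k\}$, let $G_S$ act as $G$ on the copies of $V\otimes W$ indexed by $S$, and as the identity on the others. Expanding $x$ and $y$ in orthonormal bases of the other factors gives
$$0\le\langle x\otimes y,\,G_S(x\otimes y)\rangle\le M_{|S|}.$$

We use induction, starting from $M_0=1$. If $k$ is even, (3) gives $M_k\le rM_{k-1}$.

If $k$ is odd, $J^{\otimes k}$ is a sum of terms $X\otimes Y$ with $X$ skew-symmetric on $V^{\otimes k}$. Its expectation at $x\otimes y$ is therefore zero. Since $J^{\otimes k}=\sum_S(-1)^{k-|S|}G_S$, we get $M_k\le2^k\max_{j<k}M_j$. The bound follows in both cases. ∎

## 3. Compressing a tensor square

In Sections 3 and 4, $\|\cdot\|_t$ is the unnormalized Schatten norm and $\|\cdot\|$ is the operator norm. The symbol $\mathbb E$ denotes an average over independent uniform indices. We use the following case of the noncommutative Riesz–Thorin theorem [Si, Ch. 2].

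> If a linear map on complex square matrices has norm at most $M$ for $\|\cdot\|_2$ and at most $1$ for $\|\cdot\|$, then it has norm at most $M^{2/t}$ for $\|\cdot\|_t$, for every $t\ge2$.

A *family* on a Euclidean space $W$ is a finite list of linear isometries $A_a$ from $W$ into another Euclidean space. Write $K_{ab}=A_a^\top A_b$, so that $\|K_{ab}\|\le1$ and $K_{ba}=K_{ab}^\top$.

The *overlap* of the family is $\mathbb E\|K_{ab}\|_2^2/\dim W$. The family is *$\theta$-symmetric* if there is a sign $\epsilon$ such that $K_{ab}^\top=\epsilon K_{ab}$ outside a proportion at most $\theta$ of the pairs $(a,b)$.

**Lemma 2.** *Let $(A_a)$ be a $(\delta^2/8)$-symmetric family of overlap at least $\delta>0$ on a space $W$ of dimension at most $s$. Let $t\ge2$ be an integer. Then $W\otimes W$ has a nonzero subspace $W'$ of dimension at most $s$ on which the family $(A_a\otimes A_{a'})_{a,a'}$ has overlap at least*
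$$(\delta/2)^{16t}\,s^{-8/t}.$$

*Proof.* We may assume $\dim W=s$. The letters $\alpha,\alpha'$ denote pairs $(a,b)$.

**Step 1: commutation on average.** Define
$$\Phi(X)=\mathbb E_c\,A_cXA_c^\top,\qquad \beta(X)=\Phi^*\Phi(X)=\mathbb E_\alpha K_\alpha XK_\alpha^\top .$$
The map $\beta$ is positive semidefinite for the trace inner product.

The matrix $\Omega=\Phi(I)\ge0$ has $\operatorname{tr}\Omega=s$ and $\operatorname{tr}\Omega^2=\mathbb E\|K_{ab}\|_2^2\ge\delta s$. By Cauchy–Schwarz,
$$\mathbb E\operatorname{tr}(K_{ca}K_{ab}K_{bc})=\operatorname{tr}\Omega^3\ge\delta^2s.$$
Transposing the first and third factors leaves this trace unchanged, except on a proportion at most $\delta^2/4$ of the triples. Each trace has absolute value at most $s$. Hence
$$\mathbb E\,\langle\Phi(K_{ab}),A_aA_b^\top\rangle=\mathbb E\operatorname{tr}(K_{ac}K_{ab}K_{cb})\ge\delta^2s/2.$$
Since $\|A_aA_b^\top\|_2^2=s$, it follows that
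$$s^{-1}\,\mathbb E\langle K_\alpha,\beta K_\alpha\rangle=s^{-1}\,\mathbb E\|\Phi(K_\alpha)\|_2^2\ge\mu:=\delta^4/4.$$
The numbers $s^{-1}\mathbb E\langle K_\alpha,\beta^iK_\alpha\rangle$ are the moments of a measure on $[0,\infty)$ of mass at most $1$. By Hölder's inequality,
$$s^{-1}\,\mathbb E\langle K_\alpha,\beta^tK_\alpha\rangle\ge\mu^t.\tag{4}$$

**Step 2: using the dimension.** On $W\otimes W$ put
$$p_i=\mathbb E_\alpha\,\beta^i(K_\alpha)\otimes K_\alpha,\qquad \mathcal B(X)=\mathbb E_\alpha(K_\alpha\otimes I)X(K_\alpha\otimes I)^\top .$$
Then $p_0=(\mathbb E\,A_a\otimes A_a)^\top(\mathbb E\,A_a\otimes A_a)$ and $p_{i+1}=\mathcal B(p_i)$. So $0\le p_i\le I$. Testing on the unit vector $s^{-1/2}\sum e_j\otimes e_j$ and using (4) gives $\|p_t\|\ge\mu^t$.

On $W_0\otimes W_1\otimes W_2$, a product of three copies of $W$, consider the positive semidefinite contractions
$$Q=\mathbb E_\alpha K_\alpha\otimes K_\alpha\otimes I,\qquad P_i=\mathbb E_\alpha\,\beta^i(K_\alpha)\otimes I\otimes K_\alpha .$$
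Put $\eta=\max_{0\le i<t}\|P_i^{1/2}QP_i^{1/2}\|$. We claim that
$$\eta\ge\frac{\mu^{2t}s^{-4/t}}{4t}.\tag{5}$$

Let $\omega=\mu^ts^{-2/t}/(2t)$. If $\eta\ge\omega$, then (5) holds, so assume $\eta<\omega$. Let $\pi_i$ and $\Pi_i$ be the spectral projections of $p_i$ and $P_i$ for the interval $[\omega,1]$. Then
$$\|Q\Pi_i\|^2\le\|Q^{1/2}\Pi_iQ^{1/2}\|\le\omega^{-1}\|Q^{1/2}P_iQ^{1/2}\|\le\eta/\omega .$$

Regard a matrix on $W\otimes W$ as a tensor with row indices in $W_0\otimes W_2$ and column indices in $W_1\otimes W_3$. The map $X\mapsto\mathcal B(\pi_iX)$ is then $Q\Pi_i\otimes I_{W_3}$. It has norm at most $(\eta/\omega)^{1/2}$ for $\|\cdot\|_2$ and at most $1$ for $\|\cdot\|$, also on complex matrices. By interpolation, it has norm at most $(\eta/\omega)^{1/t}$ for $\|\cdot\|_t$.

The remainder $\mathcal B((I-\pi_i)p_i)$ has operator norm at most $\omega$ and acts in dimension $s^2$. Therefore
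$$\|p_{i+1}\|_t\le(\eta/\omega)^{1/t}\|p_i\|_t+\omega s^{2/t}\qquad(0\le i<t).$$
Iterating from $\|p_0\|_t\le s^{2/t}$ gives
$$\mu^t\le\|p_t\|_t\le(\eta/\omega)s^{2/t}+t\omega s^{2/t}=(\eta/\omega)s^{2/t}+\mu^t/2.$$
This proves (5).

**Step 3: extracting a subspace.** Fix $i$ attaining $\eta$. The operator $QP_i$ has the same nonzero eigenvalues as $P_i^{1/2}QP_i^{1/2}$, so it has a real unit eigenvector $\psi$ with eigenvalue $\eta$. Write
$$\psi=\sum_{j=1}^h\sqrt{\sigma_j}\;u_j\otimes v_j,\qquad h\le s,\qquad\sum_j\sigma_j=1,$$
with $u_j\in W_0$ orthonormal and $v_j\in W_1\otimes W_2$ orthonormal.

Suppressing the dependence on $\alpha,\alpha'$, put
$$N_{jl}=\langle u_j,K_\alpha\beta^i(K_{\alpha'})u_l\rangle,\qquad K'_{jl}=\langle v_j,(K_\alpha\otimes K_{\alpha'})v_l\rangle .$$
Then
$$\eta=\langle\psi,QP_i\psi\rangle=\mathbb E\sum_{j,l}\sqrt{\sigma_j\sigma_l}\;N_{jl}K'_{jl}.$$
The matrix $N$ is a contraction, so $\sum_{j,l}\max(\sigma_j,\sigma_l)N_{jl}^2\le2$. Put $S_\lambda=\{j:\sigma_j>\lambda\}$. By Cauchy–Schwarz,
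$$\frac{\eta^2}{2}\le\mathbb E\sum_{j,l}\min(\sigma_j,\sigma_l)(K'_{jl})^2=\int_0^\infty\mathbb E\sum_{j,l\in S_\lambda}(K'_{jl})^2\,d\lambda .$$

Since $\int_0^\infty|S_\lambda|\,d\lambda=1$, there is a nonempty $S_\lambda$ for which the integrand is at least $\eta^2|S_\lambda|/2$. Let $W'$ be the span of the $v_j$ with $j\in S_\lambda$. The overlap on $W'$ is at least
$$\frac{\eta^2}2\ge\frac{\delta^{16t}\,2^{-8t}\,s^{-8/t}}{32t^2}\ge(\delta/2)^{16t}s^{-8/t}.\qquad∎$$

## 4. Proof of Theorem A and the Corollary

Write $c=c_L$, and suppose that a composition has $s\le r^L$ and $n<\frac12s^{1+c}$. Since $n\ge s$, we have $s^c>2$. Thus $\log_2r>1/(cL)$.

Let $k=2^d$ be the least power of two with $k\ge2L+2$. Then $4\le k\le4L$, and the lower bound on $r$ gives
$$r^{1/2}\ge2^{k^2+1}\ge8k.\tag{6}$$

**Parameters.** Define $t_d=2L$ and $t_i=40t_{i+1}^2$ for $0\le i<d$. Put $x_i=t_i^{-2}$ and $\delta_i=s^{-x_i}$. Then $40t_0=(80L)^k$, so
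$$c\le x_0\le\dots\le x_d=\frac1{4L^2},\qquad 32t_ix_i+\frac8{t_i}=x_{i+1}.$$
In particular, $r^{-1/4}\le\delta_i\le\frac12$ for every $i$.

**Iteration.** We construct nonzero subspaces $W^{(i)}\subseteq W^{\otimes2^i}$ of dimension at most $s$ on which the family
$$A_{\mathbf a}=A_{a_1}\otimes\dots\otimes A_{a_{2^i}}$$
has overlap at least $\delta_i$.

Take $W^{(0)}=W$. The matrix $\Omega=\mathbb E A_aA_a^\top$ has trace $s$ and size $n$. So the overlap is $\operatorname{tr}\Omega^2/s\ge s/n\ge\delta_0$.

Suppose $W^{(i)}$ has been constructed, with $i<d$. If $\mathbf a$ and $\mathbf b$ differ in every coordinate, (1) gives $K_{\mathbf{ab}}^\top=(-1)^{2^i}K_{\mathbf{ab}}$. The family is therefore $(k/r)$-symmetric, and $k/r\le\delta_i^2/8$ by (6).

Apply Lemma 2 with $t=t_i$. Since $\delta_i/2\ge\delta_i^2$, it gives a subspace $W^{(i+1)}$ with overlap at least $s^{-32t_ix_i-8/t_i}=\delta_{i+1}$.

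**The contradiction.** Consider the final family, on $W^{(d)}\subseteq W^{\otimes k}$. For a unit vector $y\in W^{(d)}$, the matrix with entries $\langle y,K_{\mathbf{ab}}y\rangle$ is the Gram matrix of the $r^k$ unit vectors $A_{\mathbf a}y$. Its trace is $r^k$ and its operator norm is at most $M_k$. By Lemma 1,
$$\mathbb E\,\langle y,K_{\mathbf{ab}}y\rangle^2\le M_k/r^k\le2^{k^2}r^{-k/2}.\tag{7}$$

Since $k$ is even, $K_{\mathbf{ab}}$ is symmetric outside a proportion at most $k/r$ of the pairs. Fix an orthonormal basis $(e_j)$ of $W^{(d)}$. For a symmetric matrix $K$ and $j\ne l$, the vectors $y_\pm=(e_j\pm e_l)/\sqrt2$ satisfy
$$\langle e_j,Ke_l\rangle^2\le\tfrac12\big(\langle y_+,Ky_+\rangle^2+\langle y_-,Ky_-\rangle^2\big).$$
Thus (7) bounds the contribution of the symmetric $K_{\mathbf{ab}}$ to the mean square of every matrix entry.

The overlap on $W^{(d)}$ is therefore at most
$$\frac kr+s\,2^{k^2}r^{-k/2}\le\frac{k+2^{k^2}}r\le r^{-1/2}.$$
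Here we used $s\le r^L$, $k\ge2L+2$ and (6). But the overlap is at least $\delta_d\ge r^{-1/4}$. This contradiction proves Theorem A. ∎

*Proof of the Corollary.* For large $s$, let $L$ be the largest integer with $(80L)^{8L}<\log s/\log(2C)$. Then $\frac12s^{1+c_L}>Cs$, so Theorem A forces $r<s^{1/L}$. Since $L$ has order $\log\log s/\log\log\log s$, part 1 follows.

For part 2, apply part 1 to the composition $(z,w)\mapsto j(z)w$.

For part 3, a real orthogonal design with $r$ antennas, $s$ variables and delay $n$ is a composition of size $[r,s,n]$, and its rate is $s/n$. Since $r\le n\le Cs$, part 1 applies as $r\to\infty$. ∎

## 5. Proof of Theorem B

Here we use three copies of $G$ and one explicit product vector. The case $\rho=1$ is trivial, so assume $\rho\ge2$. Put $m=\sqrt{rs}$, so that $\rho\le m$.

### 5.1 Notation

Let $\tau$ be the normalized trace. In this section matrices carry the inner product $\langle M,N\rangle=\tau(M^\top N)$, with norm $|\cdot|$. We write $X$ for $X\otimes I$ when $X\in\operatorname{End}V$, and $Y$ for $I\otimes Y$ when $Y\in\operatorname{End}W$. By (2),
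$$\tau(GX)=\tau(X),\qquad\tau(GY)=\tau(Y).\tag{8}$$
The partial transpose $(X\otimes Y)^\Gamma=X\otimes Y^\top$ is a self-adjoint isometry that preserves symmetric matrices. Put $H=G^\Gamma=I-J$.

Take a singular value decomposition
$$J=\sum_{i\ge1}\lambda_i\,X_i\otimes Y_i,\qquad\lambda_i>0,$$
where $(X_i)$ and $(Y_i)$ are orthonormal systems of skew-symmetric matrices. By (8), each of the systems $(X_iG^{1/2})$ and $(Y_iG^{1/2})$ is orthonormal. Together with (3), this gives
$$\lambda_i=-\langle X_iG^{1/2},Y_iG^{1/2}\rangle\le1,\qquad \kappa:=\sum_i\lambda_i^2=\tau(G^2)-1\le\rho.\tag{9}$$

Let $\mathcal H=\operatorname{End}(V\otimes W)\otimes\operatorname{End}(V\otimes W)$. Let $J_1,J_2,J_3$ send $M\otimes N$ to $JM\otimes N$, $MJ\otimes N$ and $M\otimes JN$ respectively. The operator
$$\mathcal G=(1+J_1)(1+J_2)(1+J_3):\quad M\otimes N\mapsto GMG\otimes GN$$
is positive semidefinite. Define
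$$u=\sum_{d,e\ge1}\lambda_d\lambda_e\,(X_d\otimes Y_e)\otimes(X_e\otimes Y_d),\qquad q=\langle u,\mathcal Gu\rangle .$$

### 5.2 An upper bound for $q$

Group the first $\operatorname{End}V$ with the second $\operatorname{End}W$, and the first $\operatorname{End}W$ with the second $\operatorname{End}V$. For this grouping $u$ is a product vector. Each of $J_1,J_2,J_3$ and $J_1J_2J_3$ is a sum of tensor products of two skew-symmetric operators, so its expectation at $u$ vanishes. Hence
$$q=\kappa^2+q_{12}+q_{13}+q_{23},\qquad q_{ab}=\langle u,J_aJ_bu\rangle.\tag{10}$$

Put
$$\xi_i=G^{1/2}X_iG^{1/2},\qquad \zeta_i=G^{1/2}Y_iG^{1/2},\qquad \mathcal E=\Big|\sum_i\lambda_i\,\xi_i\otimes\zeta_i\Big|^2 .$$

**The term $q_{12}$.** Expanding $G=I+J$ gives
$$\langle\xi_i,\xi_j\rangle=\delta_{ij}+\sum_d\lambda_d^2\,\tau(X_d^\top X_iX_dX_j^\top),$$
and likewise for $\zeta$ and $Y$. Therefore
$$q_{12}=\sum_{i,j}\lambda_i\lambda_j\big(\langle\xi_i,\xi_j\rangle-\delta_{ij}\big)\big(\langle\zeta_i,\zeta_j\rangle-\delta_{ij}\big)\le\mathcal E+\kappa .$$

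**The terms $q_{13}$ and $q_{23}$.** Let
$$c_{ik}=\tau\big(J(X_i\otimes Y_k)J\big)=\sum_{d,d'}\lambda_d\lambda_{d'}\,\tau(X_{d'}X_iX_d)\,\tau(Y_{d'}Y_kY_d).$$
For skew-symmetric matrices, $\tau(ABC)=-\tau(ACB)$. Expanding and using this rule gives
$$q_{13}=q_{23}=\sum_{i,k}\lambda_i\lambda_k\,c_{ik}c_{ki},\qquad \langle\xi_i,\zeta_k\rangle=-\tau(GX_iGY_k)=c_{ik}-2\lambda_i\delta_{ik}.$$
Substituting the second identity into the first,
$$q_{13}=\Big\langle\sum_i\lambda_i\,\xi_i\otimes\zeta_i,\ \sum_k\lambda_k\,\zeta_k\otimes\xi_k\Big\rangle+4\sum_i\lambda_i^3(c_{ii}-\lambda_i).$$

By (3) and (8), $|X_iJ|^2=\tau(G^2X_i^\top X_i)-1\le\rho$, and similarly $|Y_iJ|^2\le\rho$. So $|c_{ii}|\le\rho$, and (9) gives $q_{13}\le\mathcal E+4\rho^2$. Now (10) yields
$$q\le3\mathcal E+10\rho^2.\tag{11}$$

**A bound for $\mathcal E$.** The number $\mathcal E$ is the inner product of
$$\sum_i\lambda_i\,GX_iG^{1/2}\otimes Y_iG^{1/2}\qquad\text{and}\qquad\sum_i\lambda_i\,X_iG^{1/2}\otimes GY_iG^{1/2}.$$
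By orthonormality, these vectors have squared norms
$$S_V=\sum_i\lambda_i^2\,|GX_iG^{1/2}|^2,\qquad S_W=\sum_i\lambda_i^2\,|GY_iG^{1/2}|^2 .$$
Hence
$$\mathcal E\le\sqrt{S_VS_W}.\tag{12}$$

### 5.3 Three test vectors

Define $z_W,z_V,z_0\in\mathcal H$ by their inner products with $(X\otimes Y)\otimes(X'\otimes Y')$, as in the table below.

Identify $\mathcal H$ with $(V\otimes W)^{\otimes4}$, where factors $1,2$ are the row and column indices of the first matrix and factors $3,4$ are those of the second. Then $J_a$ acts as $J$ on factor $a$. Each test vector is a multiple of a product of identity tensors, which pair the indices as shown.

| vector | inner product | norm | pairing in $V$ | pairing in $W$ |
|---|---|---|---|---|
| $z_W$ | $\tau(X)\tau(X')\tau(YY'^\top)$ | $s$ | $(12)(34)$ | $(13)(24)$ |
| $z_V$ | $\tau(XX'^\top)\tau(Y)\tau(Y')$ | $r$ | $(13)(24)$ | $(12)(34)$ |
| $z_0$ | $\tau(XX'^\top)\tau(YY')$ | $rs$ | $(13)(24)$ | $(14)(23)$ |

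Let $z$ be one of these vectors. Its two pairings together connect $\{1,2,3,4\}$. So every nonempty $S\subseteq\{1,2,3\}$ has an element that is paired with an element outside $S$. Every term of $\langle z,\prod_{a\in S}J_a\,z\rangle$ then contains a factor $\tau(X_i)$ or $\tau(Y_i)$, and vanishes.

Thus $\langle z,\mathcal Gz\rangle=|z|^2$. Cauchy–Schwarz for the form $\mathcal G$ gives
$$|\langle z,\mathcal Gu\rangle|\le|z|\sqrt q.\tag{13}$$

To compute these inner products, set $\lambda_0=1$, $X_0=I$ and $Y_0=I$. Then
$$\mathcal Gu=\sum_{\substack{i,j,k\ge0\\ d,e\ge1}}\lambda_i\lambda_j\lambda_k\lambda_d\lambda_e\,(X_iX_dX_j\otimes Y_iY_eY_j)\otimes(X_kX_e\otimes Y_kY_d).\tag{14}$$

**Testing with $z_W$ and $z_V$.** We have $\tau(X_kX_e)=-\delta_{ke}$ and $\tau(X_iX_dX_j)=\tau(X_i^\top X_j^\top X_d^\top)$. So (14) and (8) give
$$
\begin{aligned}
-\langle z_W,\mathcal Gu\rangle&=\sum_{e\ge1}\lambda_e^2\,\tau(HY_eHJY_e^\top)\\
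&=\sum_{e\ge1}\lambda_e^2\,\tau\big((G-2)Y_e(G^2-3G+2)Y_e^\top\big)\\
&=S_W-\sum_{e\ge1}\lambda_e^2\big(3\tau(GY_eGY_e^\top)+2\tau(G^2Y_e^\top Y_e)-4\big).
\end{aligned}
$$
Both traces in the last line are at most $\rho$. By (9) and (13),
$$S_W\le s\sqrt q+5\rho^2\le s(\sqrt q+5\rho).$$

Interchanging $V$ and $W$ preserves the definition of $u$, so also $S_V\le r(\sqrt q+5\rho)$. Inserting these bounds into (11) and (12) gives $q\le3m\sqrt q+25m^2$. Hence
$$\sqrt q\le7m.\tag{15}$$

**Testing with $z_0$.** Let
$$Z=(J^2-J)^\Gamma=\sum_{i\ge0,\ d\ge1}\lambda_i\lambda_d\,X_iX_d\otimes Y_dY_i .$$
This matrix is symmetric. Apart from its coefficient, a term of (14) pairs with $z_0$ to give
$$\tau(X_k^\top\cdot X_iX_d\cdot X_jX_e^\top)\;\tau(Y_k\cdot Y_dY_i\cdot Y_eY_j).$$
Summing,
$$\langle z_0,\mathcal Gu\rangle=-\tau(HZ^2)=\tau(GZ^2)-2\tau(Z^2).$$
By (3) and (9), $\tau(Z^2)=\tau\big(J^2(G-2)^2\big)\le\rho^2\kappa\le m^3$. So (13) and (15) give
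$$\tau(GZ^2)\le9m^3.\tag{16}$$

### 5.4 Conclusion

Since $G\ge0$ and $\tau(G)=1$, Cauchy–Schwarz and (16) give $|\tau(GZ)|\le3m^{3/2}$.

Put $g=\tau(G^2)$. Then $\tau(G^3)\ge g^2$, and so
$$-\tau(GZ)=-\tau\big(H(J^2-J)\big)=\tau\big((G-1)(G-2)^2\big)\ge g^2-5g+4 .$$
Thus $(g-1)(g-4)\le3m^{3/2}$, which implies $g\le4+\sqrt3\,m^{3/4}$.

Finally, $G$ has rank at most $n$ and trace $rs$, so $g\ge rs/n$. Therefore
$$\frac{rs}{n}\le4+\sqrt3\,(rs)^{3/8}.\qquad∎$$

## References

[CD] G. Crandall and J. Dodziuk, *Integral structures on H-type Lie algebras*, J. Lie Theory 12 (2002).

[CW] Q.-S. Chi and H. Wang, *Orthogonal multiplications of type [3,4,p], p ≤ 12*, arXiv:1705.04762.

[FM] K. Furutani and I. Markina, *Existence of the lattice on general H-type groups*, arXiv:1305.6814.

[GKM] M. Godoy Molina, A. Korolko and I. Markina, *Sub-semi-Riemannian geometry of general H-type groups*, arXiv:1207.5608.

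[Hr] P. Hrubeš, *A subquadratic upper bound on sum-of-squares composition formulas*, CCC 2024, LIPIcs 300, 12:1–12:11.

[HWY1] P. Hrubeš, A. Wigderson and A. Yehudayoff, *Non-commutative circuits and the sum-of-squares problem*, J. Amer. Math. Soc. 24 (2011).

[HWY2] P. Hrubeš, A. Wigderson and A. Yehudayoff, *An asymptotic bound on the composition number of integer sums of squares formulas*, Canad. Math. Bull. 56 (2013), 70–79.

[Ka] A. Kaplan, *Fundamental solutions for a class of hypoelliptic PDE generated by composition of quadratic forms*, Trans. Amer. Math. Soc. 258 (1980).

[NC] *Exponential lower bounds for non-commutative circuits*, arXiv:2612.06725, paragraph "Independent Works".

[Pe] A. Peres, *Separability criterion for density matrices*, Phys. Rev. Lett. 77 (1996).

[Sh] D. B. Shapiro, *Compositions of Quadratic Forms*, de Gruyter, 2000.

[Si] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., Amer. Math. Soc., 2005.

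[TJC] V. Tarokh, H. Jafarkhani and A. R. Calderbank, *Space-time block codes from orthogonal designs*, IEEE Trans. Inform. Theory 45 (1999).

[ZZ] C. Zhang and H. Zhu, *The Hurwitz sum-of-squares problem depends on the base field*, arXiv:2605.00590.
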